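# The two-weight rectangular Hardy inequality beyond dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1985 Sawyer characterized the two-weight $L^p\to L^q$ inequality, $1<p\le q<\infty$, for the rectangular Hardy operator in the plane. We solve the corresponding problem in dimension three, with no structural assumptions on the weights. For $p=q$ the criterion uses an explicit finite-parameter family of test functions of a new kind. Testing on indicators, even of all measurable sets, is insufficient. For $p<q$ we solve the problem in every dimension. In dimension four, the case $p=q$ contains the norm problem for arbitrary nonnegative matrices.

## 1. Introduction

Order $\mathbb R^n$ coordinatewise, and put $D(z)=\{x:x\le z\}$ and $U(z)=\{y:y\ge z\}$. A *box* is a product of compact intervals. A *weight* is a nonnegative locally integrable function, identified with its measure. For weights $\sigma,\omega$ let
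$$Tf(y)=\int_{D(y)}f\,d\sigma,\qquad T^*g(x)=\int_{U(x)}g\,d\omega,\qquad N_{p,q}=\|T\|_{L^p(\sigma)\to L^q(\omega)}.$$
Up to a logarithmic change of variables, $N_{p,q}$ is the best constant in the rectangular Hardy inequality
$$\Big(\int_{(0,\infty)^n}\Big(\int_0^{y_1}\!\!\cdots\!\int_0^{y_n}h\Big)^q\omega(y)\,dy\Big)^{1/q}\le C\Big(\int_{(0,\infty)^n}h^p\sigma^{1-p}\Big)^{1/p}.$$
The problem is to decide, in terms of the weights, when this constant is finite. The Muckenhoupt constant is
$$A_{p,q}=\sup_z\ \sigma(D(z))^{1/p'}\omega(U(z))^{1/q}.$$

### Previous results

Let $1<p\le q<\infty$.

- For $n=1$, $N_{p,q}\approx A_{p,q}$ (Muckenhoupt [8], Bradley [1]).
- For $n=2$, Sawyer [11] characterized the inequality by three conditions, all obtained by testing $T$ and $T^*$ on indicators of orthants. Stepanov and Ushakova [12] showed that $A_{p,q}<\infty$ alone suffices when $n=2$ and $p<q$.
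- For $n\ge3$, the characterizations known to me require structural assumptions, such as one weight being a product of functions of one variable. See [10] and [12, §§1, 4].

For the related problem on products of trees, Paparizos and Psaromiligkos [9] recently proved a testing theorem in all dimensions. It too assumes that one weight has product or "corner" structure. They also survey the known counterexamples for general weights on the bi-tree.

### New results

Fix $1<p<\infty$ and put $s=\lceil p-1\rceil$. For boxes $Q,B_0,\dots,B_s$ define
$$\Psi(y)=1_Q(y)\,\sigma(B_0\cap D(y))\prod_{j=1}^s\sigma(B_j\cap D(y))^{(p-1)/s}.\tag{1}$$
Let $S$ be the least constant such that, for all choices of the boxes,
$$\int\Big(\int_{U(x)}\Psi^{1/p'}d\omega\Big)^{p'}d\sigma(x)\le S^{p'}\int\Psi\,d\omega.\tag{2}$$
Define $S^*$ in the same way, interchanging $(\sigma,D,p)$ with $(\omega,U,p')$. For $p=2$, the test functions in (2) are simply $1_Q\sqrt{T1_{B_0}\,T1_{B_1}}$.

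**Theorem 1.** Let $n=3$ and $1<p<\infty$. For all weights,
$$\max(S,S^*)\le N_{p,p}\le C_p\max(S,S^*).$$

The direct analogue of Sawyer's theorem fails, in a strong sense.

**Theorem 2.** Let $n\ge3$ and $1<p<\infty$. There are weights with $N_{p,p}=\infty$ such that, for every measurable set $E$,
$$\int(T1_E)^p\,d\omega\le C\sigma(E),\qquad \int(T^*1_E)^{p'}d\sigma\le C\omega(E).$$

Off the diagonal, one condition suffices in every dimension.

**Theorem 3.** For every $n$ and $1<p<q<\infty$,
$$A_{p,q}\le N_{p,q}\le(1-2^{1/q-1/p})^{-n}A_{p,q}.$$

**Theorem 4.** Let $A$ be a finite matrix of nonnegative integers with no zero row. There are explicit finite sets $X,Y\subset\mathbb R^4$ such that the matrix $(1_{x\le y})_{y\in Y,x\in X}$ arises from $A$ by replacing each entry $A_{lk}$ with a sum of $A_{lk}$ permutation matrices of a common size. Thickening these points to small cubes of mass one gives weights with $N_{p,p}=\|A\|_{\ell^p\to\ell^p}$ for every $p$.

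Theorems 1 and 3 settle dimension three in Sawyer's full range $1<p\le q<\infty$. I do not give a criterion for $p=q$ and $n\ge4$. By Theorem 4, any such criterion would also estimate the norms of arbitrary nonnegative matrices. The range $q<p$ is not considered.

### Method

The proof of Theorem 1 bears some resemblance to the discretization and antidiscretization scheme of Křepela, Mihula and Turčinová [7], which builds on [5, 6]. There one cuts an interval along the geometric levels of two monotone functions, so that on each piece one of them is essentially constant. Degenerate cases are retained rather than assumed away. The discrete information is then converted back into integral conditions.

We work with the dyadic levels of the two monotone functions attached to an extremizer of $T$. In dimension three, a further case can occur in which neither function is essentially constant on the relevant orthants. We show that the *distribution of levels* of one of them is then stable (§3). Antidiscretizing this distribution produces the products (1) (§4). All proofs are self-contained.

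## 2. Discretization

In §§2–4, $n=3$. Let $\mu,\nu$ be finite absolutely continuous measures such that
$$d\pi(x,y)=1_{x\le y}\,d\mu(x)\,d\nu(y)$$
is a probability measure. Define two continuous monotone functions and their levels by
$$a(z)=\nu(U(z)),\quad b(z)=\mu(D(z)),\quad k(z)=\lfloor\log_2a(z)\rfloor,\quad l(z)=\lfloor\log_2b(z)\rfloor.$$
Let $X_k=\{z:k(z)=k\}$ and $\mu_k=\mu|_{X_k}$. The conditional laws of $\pi$ are
$$P_y=\mu|_{D(y)}/b(y),\qquad P^x=\nu|_{U(x)}/a(x).$$
Put
$$\rho_k(y)=P_y(X_k),\quad \rho_l^*(x)=P^x\{z:l(z)=l\},\quad \rho(x,y)=\rho_{k(x)}(y),\quad \rho^*(x,y)=\rho^*_{l(y)}(x).$$

An *edge* is a pair $x\le y$ for which $a(x),b(y),\rho(x,y),\rho^*(x,y)$ are positive. This holds $\pi$-almost everywhere. A *random edge* has law $\pi$.

To *attach* a point to $y$, or to $x$, means to sample it from $P_y$, or from $P^x$, conditionally independently of everything else. Each new pair is again a random edge. The law of a tree built in this way does not depend on which of its edges is sampled first.

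Sets defined below by existential quantifiers are analytic, hence universally measurable. When necessary we pass to Borel subsets of equal measure. We also use the following elementary fact, valid for any finite measure $\lambda$ and measurable real function $h$:
$$\lambda\big\{x:\ \lambda\{h\le h(x)\}\le t\big\}\le t.\tag{3}$$

Let $z[i,t]$ denote $z$ with its $i$th coordinate replaced by $t$. Write $y\preceq w$ if $y_j\le w_j$ for at least two indices $j$. Any two points of $\mathbb R^3$ are comparable in this sense.

**Lemma 5.** If $\nu\{w\in Z:y\preceq w\}\le t$ for all $y\in Z$, then $\nu(Z)\le2t$. Consequently,
$$\pi\{(x,y):\max_i a(y[i,x_i])<\eta\,a(x)\}\le6\eta.\tag{4}$$

*Proof.* Comparability gives $\nu(Z)^2\le2t\nu(Z)$. For (4), fix $x$ and note that $\{w\ge x:y\preceq w\}=\bigcup_iU(y[i,x_i])$ for $y\ge x$. Apply the first assertion with $t=3\eta a(x)$. ∎

**Lemma 6.** Let $\lambda$ and $\kappa$ be finite Borel measures on $\mathbb R^3$ and $\mathbb R$, and let $h\ne j$ be indices. Suppose that for each $x$ in a measurable set $E$ there is $q>x_j$ with
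$$\lambda\{z\in E:z_h\le x_h,\ z_j<q\}\le\kappa([x_j,q)).$$
Then $\lambda(E)\le\kappa(\mathbb R)$.

*Proof.* The hypothesis passes to subsets, so we may assume $E$ compact. Consider the numbers $t$ satisfying
$$\lambda(E\cap\{z_j<t\})\le\kappa((-\infty,t)).$$
All sufficiently negative $t$ qualify. Suppose that the supremum $t_*$ of these numbers is finite. Then $t_*$ qualifies by monotone convergence. The set $E\cap\{z_j\ge t_*\}$ is nonempty, since otherwise larger numbers would qualify. Choose $x$ in it with $x_h$ maximal. The associated $q>t_*$ qualifies, a contradiction. Hence $t_*=\infty$. ∎

For an edge $(x,y)$ put
$$R_j(x,y)=\{z:x_j\le z_j<y_j,\ z_i\le x_i\text{ for }i\ne j\}.$$

**Lemma 7.** Fix $y,k,j$, an interval $I$, and numbers $\lambda>0$, $0<c\le1$, $0<t\le\infty$. Let $\kappa$ be the $j$th marginal of $P_y$. Suppose that each $x$ in a measurable set $E\subset X_k\cap D(y)\cap\{x_j\in I\}$ has an edge $(x,\hat y)$ with
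$$\hat y_j\le y_j,\qquad \hat y_i\ge y_i\ \text{ for some }i\ne j,$$
$$P_{\hat y}(R_j(x,\hat y))\ge c,\qquad \rho_k(\hat y)\le\lambda,\qquad b(\hat y)\le t\,b(y).$$
Then $P_y(E)\le2\lambda c^{-1}\min(1,\kappa(I)+t)$.

*Proof.* Split $E$ according to the two choices of $i$, and consider one part $E'$. Let $h$ be the remaining index.

Let $x\in E'$. Since $R_j(x,\hat y)\subset D(y)$ and $\kappa$ has no atoms, there is $q\in(x_j,\hat y_j]$ with $\kappa([x_j,q))=c\,b(\hat y)/b(y)$. The set $\{z\in E':z_h\le x_h,\ z_j<q\}$ lies in $X_k\cap D(\hat y)$. Its $P_y$-measure is therefore at most
$$\lambda\, b(\hat y)/b(y)=\lambda c^{-1}\kappa([x_j,q)).$$
All the intervals $[x_j,q)$ lie in one interval $I'$ with $\kappa(I')\le\kappa(I)+t$. Apply Lemma 6 with the measure $\lambda c^{-1}\kappa|_{I'}$ on the line. ∎

## 3. Stability of the distribution of levels

**Proposition 8.** There are absolute constants $\tau,c_0\in(0,1)$ with the following property. Suppose that
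$$\mathbb E(\rho+\rho^*)\le\tau,\qquad \pi\{\rho\ge\rho^*\}\ge\tfrac12,$$
and let $H$ be a set of edges with $\pi(H)\ge\frac9{10}$. Take a random edge $(x,y)$. Attach $u$ and $v$ to $y$, attach $y'$ to $x$, and attach $w$ to $u$. After a permutation of the coordinates, the following hold simultaneously with probability at least $c_0$:

1. $(u,y),(u,y'),(v,y),(v,y'),(v,w)\in H$;
2. $y_j,y_j'\le w_j$ for $j=1,2$, and $a(w[3,v_3])\ge a(v)/100$;
3. $\rho(u,y')\ge c_0\rho(u,y)$ and $\min(\rho(v,y'),\rho(v,w))\ge c_0\rho(v,y)$.

*Proof.* Put $\tau=2^{-3M}$. The integer $M$ is chosen last, and $o(1)$ denotes a quantity tending to zero as $M\to\infty$, uniformly in $\mu,\nu,H$. All other constants are absolute and independent of $M$.

**Step 0: regular edges.** Let $m(x,y)=\lfloor\log_2(1/\rho(x,y))\rfloor$. Counting levels shows that, for every $y$ and every integer $K$,
$$P_y\{x:m(x,y)\ge M,\ |k(x)-K|\le m(x,y)\}\le\sum_{m\ge M}(2m+1)2^{-m}=o(1).\tag{5}$$
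Call an edge *regular* if
$$\max_k\rho_k(y)\le2^{-M},\qquad \max_l\rho^*_l(x)\le2^{-M},$$
$$a(y)\le2^{-m(x,y)}a(x),\qquad b(x)\le2^{-M}b(y).$$
Regular edges have $m\ge M$.

A random edge is regular with probability $1-o(1)$. The first condition follows from Markov's inequality and $\mathbb E\rho=\mathbb E\sum_k\rho_k(y)^2$. The third is trivial if $a(y)=0$, and otherwise follows from (5) with $K=k(y)$. The second and fourth follow by symmetry.

**Step 1: choosing the coordinates.** By (3), we have $a(x[j,y_j])\ge a(x)/100$ for all $j$, outside an event of probability $3/100$. Combine this with (4) for $\eta=1/100$. After permuting the coordinates, we obtain a set $G_0\subset H$ of regular edges with $\pi(G_0)\ge1/10$ on which
$$\rho\ge\rho^*,\qquad a(y[3,x_3])\ge a(x)/100,\qquad a(x[3,y_3])\ge a(x)/100.$$

If $(x,y),(u,y)\in G_0$ and $k(u)\ge k(x)+8$, then
$$u_3<x_3,\qquad\text{and}\qquad u_1<x_1\ \text{ or }\ u_2<x_2.\tag{6}$$
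Indeed, otherwise $x\le y[3,u_3]$ or $x\le u[3,y_3]$. Either gives $a(x)\ge a(u)/100$, whereas $a(u)>128a(x)$.

By Cauchy–Schwarz and symmetry, such triples $(x,y,u)$ have probability at least $1/200-o(1)$. By (6), almost surely they satisfy $u\in R_1(x,y)\cup R_2(x,y)\cup D(x)$. Also $P_y(D(x))\le2^{-M}$. After possibly interchanging the first two coordinates, we obtain $G_1\subset G_0$ and $c_1>0$ such that
$$\pi(G_1)\ge c_1,\qquad P_y(R_1(x,y))\ge c_1\ \text{ on }G_1.$$

**Step 2: the same bound for $R_2$.** Let $L>1/c_1$ be a power of two, to be chosen. For fixed $x$ and $m$, put
$$Y_m=\{y:(x,y)\in G_1,\ m(x,y)=m\}.$$
Call $\hat y\in Y_m$ a *predecessor* of $y\in Y_m$ if $b(\hat y)\le b(y)/L$ and $\hat y\not\le y$.

Fix $\hat y\in Y_m$. If $y\in Y_m$ has no predecessor and $l(y)\ge l(\hat y)$, then either $y\ge\hat y$ or $l(y)\le l(\hat y)+\log_2L$. Regularity gives $P^x(U(\hat y))\le2^{-m}$. Each level of $l$ that meets $Y_m$ has $P^x$-measure at most $2^{-m}$, because $\rho^*\le\rho$ on $G_1$.

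Letting $l(\hat y)$ decrease to its infimum, we find that the points of $Y_m$ without a predecessor have $P^x$-measure at most $(2+\log_2L)2^{-m}$. Summing over $m\ge M$, the set $G_1'\subset G_1$ of edges with a predecessor satisfies $\pi(G_1')\ge c_1-o(1)$.

A predecessor has $\hat y_1<y_1$, since otherwise $R_1(x,y)\subset D(\hat y)$ and $b(\hat y)\ge c_1b(y)$. Hence $\hat y_i>y_i$ for some $i\ne1$.

Now fix $y$, and divide the first coordinate axis into $L$ intervals of equal $P_y$-marginal measure. Lemma 7, with $\lambda=2\rho_k(y)$ and $t=1/L$, gives for each of these intervals $I$
$$P_y\{x\in X_k:(x,y)\in G_1',\ x_1\in I\}\le\frac{8\rho_k(y)}{c_1L}.\tag{7}$$
Put
$$F(k,I)=P_y\{u:(u,y)\in G_1',\ k(u)\ge k,\ u_1\in I\}.$$
Let $I(k)$ be the leftmost interval with $F(k,I)>L^{-2}$, if there is one. Discard two kinds of edges $(x,y)\in G_1'$:

- those for which the interval $I\ni x_1$ has $F(k(x),I)\le L^{-2}$; by (3), these have measure at most $1/L$;
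- those with $x_1\in I(k(x))$; by (7), these have measure at most $8/(c_1L)$.

For a remaining edge, $I(k(x))$ exists and lies to the left of $x_1$. Among the points $u$ counted by $F(k(x),I(k(x)))$, those with $k(u)<k(x)+8$ or $u\le x$ have $P_y$-measure at most $9\cdot2^{-M}$. By (6), almost all the others lie in $R_2(x,y)$. Thus $P_y(R_2(x,y))\ge L^{-2}-o(1)$.

Choosing $L$ large, we obtain $G_2\subset G_1$ and $c_2>0$ such that $\pi(G_2)\ge c_2$ and $P_y(R_j(x,y))\ge c_2$ on $G_2$ for $j=1,2$.

**Step 3: monotonicity.** Remove from $G_2$ each edge $(x,y)$ for which some $(x,\hat y)\in G_2$ satisfies
$$\hat y_3\ge y_3,\qquad \hat y_j\le y_j\ \text{ for some }j\in\{1,2\},\qquad \rho(x,\hat y)\le\lambda_0\rho(x,y).$$
Apply Lemma 7 with $\lambda=\lambda_0\rho_k(y)$, $I=\mathbb R$ and $t=\infty$, and sum over $j$ and $k$. The measure removed is at most $4\lambda_0/c_2$.

For small $\lambda_0$ we are left with a set $G\subset G_0$ and a constant $c\in(0,1)$ such that $\pi(G)\ge c$ and the following hold.

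- **(G1)** If $(x,y)\in G$, then $\nu\{z:z_1\ge y_1,\ z_2\ge y_2,\ x_3<z_3\le y_3\}\ge c\,a(x)$.
- **(G2)** If $(x,y)\in G$, $z\ge x$, and $z_j\ge y_j$ for some $j\in\{1,2\}$, then $b(z)\ge c\,b(y)$.
- **(G3)** If $(x,y),(x,z)\in G$, $z_3\ge y_3$, and $\rho(x,z)\le c\rho(x,y)$, then $z\ge y$.

In (G1) the measure equals $a(y[3,x_3])-a(y)\ge(1/100-2^{-M})a(x)$. In (G2) we use $R_j(x,y)\subset D(z)$. All three properties are symmetric in the first two coordinates.

**Step 4: stability at one level.** A *fork* is a triple $(x,y,u)$ with $(x,y),(u,y)\in G$ and $k(x)<k(u)$. Let $\Phi_u(t)=P^u\{b\le t\}$. For a fork, let $W(x,y,u)$ be the set of $z\ge x$ such that $(u,z)\in G$ and
$$b(z)\ge c\,b(y),\qquad \rho(u,z)>\tfrac c2\rho(u,y),\qquad \Phi_u(c\,b(z))<\Phi_u(b(y))+\tfrac1M.\tag{8}$$
We claim that, for each fixed $\delta>0$,
$$\mathbb P\big\{(x,y,u)\text{ is a fork and }P^x(W(x,y,u))<\delta\big\}\le4\delta/c+o(1).\tag{9}$$

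By (5) and regularity, we may restrict attention to forks with $k(u)-k(x)>m(u,y)$ and $u\not\le x$. For these, (6) gives $u_3<x_3$, so $x_1<u_1$ or $x_2<u_2$. By symmetry it suffices to bound the contribution of the forks with $x_1<u_1$ by $2\delta/c+o(1)$.

Fix $u$. For such a fork put
$$V=\{z:(u,z)\in G,\ z_2\ge y_2,\ z_3>x_3\}\subset U(x).$$
If $P^x(W)<\delta$, then either (a) $\nu(V)\le2\delta a(x)$, or (b) $\nu(V\setminus W)\ge\delta a(x)$.

*Forks of type (a).* Let $E$ be the set of points $y$ that occur in these forks. The set in (G1) lies in $U(u)$. Hence each $y\in E$ has a partner $x$ with $x_3<y_3$ and
$$\nu\{z\in E:z_2\ge y_2,\ z_3>x_3\}\le\frac{2\delta}{c}\,\nu\{z\in U(u):x_3<z_3\le y_3\}.$$
Lemma 6, applied after the reflection $z\mapsto-z$, gives $P^u(E)\le2\delta/c$.

*Forks of type (b).* Group these according to the three integers
$$m=m(u,y),\qquad d=k(u)-k(x)>m,\qquad \lfloor M\Phi_u(b(y))\rfloor.$$
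Let $(x,y,u)$ and $(\tilde x,\tilde y,u)$ be in the same group. We show that $\tilde y_3>x_3$.

Suppose not, and let $z\in V\setminus W(x,y,u)$. Then $z_3>\tilde y_3$. The first condition of (8) holds by (G2), so one of the other two fails.

- If the second fails, then $\rho(u,z)\le c\rho(u,\tilde y)$, and (G3) gives $z\ge\tilde y$.
- If the third fails, then $\Phi_u(c\,b(z))>\Phi_u(b(\tilde y))$, so $c\,b(z)>b(\tilde y)$. Applying (G2) to the edge $(u,z)$ again gives $z\ge\tilde y$.

Consequently
$$\delta a(x)\le a(\tilde y)\le2^{-M}a(\tilde x)\le2^{1-M}a(x),$$
which is false for large $M$. So $\tilde y_3>x_3$.

Since also $\tilde y_1\ge u_1>x_1$, every $\tilde y$ in the group with $\tilde y_2\ge y_2$ lies in $U(x)$. Moreover $a(x)\le2^{1-d}a(u)$. Letting $y_2$ decrease to its infimum, the points $y$ of the group have $P^u$-measure at most $2^{1-d}$. The total over all groups is at most
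$$(M+1)\sum_{m\ge M}\sum_{d>m}2^{1-d}=o(1).$$
This proves (9).

**Step 5: conclusion.** Forks have probability at least $c^2/2-o(1)$. By (9) with small $\delta$, there is $c_3>0$ such that, with probability at least $c_3$, the triple $(x,y,u)$ is a fork and $y'\in W(x,y,u)$.

Given $(x,y,y')$, the points $u,v$ are independent and identically distributed. By Cauchy–Schwarz and symmetry, the following therefore has probability at least $c_3^2/2-o(1)$: the triples $(x,y,u)$, $(x,y,v)$ and $(u,y,v)$ are forks, and
$$y'\in W(x,y,u)\cap W(x,y,v).$$
Apply (9) to $(u,y,v)$ with a smaller $\delta$. With probability at least some $c_4>0$, we have in addition $w\in W(u,y,v)$.

By the last condition in (8) for $y'\in W(x,y,u)$, and by regularity,
$$P^u\{w:c\,b(y)\le b(w)\le c^{-2}b(y')\}\le1/M+O(2^{-M}).$$
Indeed, the range $(b(y),c\,b(y')]$ has probability below $1/M$, and the rest of the range meets a bounded number of levels.

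Discard this event. Since $b(w)\ge c\,b(y)$, we then have
$$c\,b(w)>c^{-1}b(y')\ge\max(b(y),b(y')).$$
Applying (G2) to the edge $(v,w)$ gives $y_j,y_j'<w_j$ for $j=1,2$. The remaining assertions follow from (8) and $G\subset G_0\subset H$. ∎

## 4. Antidiscretization: proof of Theorem 1

The lower bound is immediate, because (2) is the norm inequality for $T^*$ applied to $\Psi^{1/p'}$.

### 4.1. An extremizer

Restricting both weights to a large cube does not increase $S$ or $S^*$, and the restricted norms increase to $N_{p,p}$. So assume that both weights are supported in a cube. We may then omit $Q$ and allow orthants among the boxes. Multiplying $\omega$ by $t$ multiplies each of $N_{p,p},S,S^*$ by $t^{1/p}$. Thus we may assume $N_{p,p}=1$, and must prove $\max(S,S^*)\ge c_p>0$.

If $f_i\to f$ weakly in $L^p(\sigma)$, then $Tf_i\to Tf$ pointwise and boundedly. Hence there is $f\ge0$ with $\|f\|_p=\|Tf\|_p=1$. Put $g=(Tf)^{p-1}$. Then $\int fT^*g\,d\sigma=1$ and $\|T^*g\|_{p'}\le1$. Equality in Hölder's inequality gives $T^*g=f^{p-1}$.

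Apply §2 to $\mu=f\sigma$ and $\nu=g\omega$. We have
$$f=a^{p'-1}\quad\sigma\text{-a.e.},\qquad g=b^{p-1}.$$
Reflecting $\mathbb R^3$ and interchanging $(\sigma,p,f)$ with $(\omega,p',g)$ interchanges $\rho$ with $\rho^*$ and $S$ with $S^*$. We call this *duality*.

Let $\psi$ be a nonnegative multiple of $\Psi/b^p$, where $\Psi$ has the form (1) and vanishes on $\{b=0\}$. Since $b^p\omega$ and $a^{p'}\sigma$ are the marginals of $\pi$, inequality (2) reads
$$\mathbb E\Big(\int\psi^{1/p'}dP^x\Big)^{p'}\le S^{p'}\,\mathbb E\psi(y).$$
Attach $y'$ to $x$. Hölder's inequality gives
$$\mathbb E\min(\psi(y),\psi(y'))\le\mathbb E\big[\psi(y)^{1/p}\psi(y')^{1/p'}\big]\le S\,\mathbb E\psi(y).\tag{10}$$

### 4.2. Replacing levels by boxes

Fix $0<\eta\le1/100$. Constants in $\lesssim$ and $\gtrsim$ may depend on $p$ and $\eta$. Eventually $\eta$ will be an absolute constant.

If $\mu_k(D(w))>0$, define the point $q(k,w)$ by letting $q_j(k,w)$ be the least $t$ with
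$$\mu_k\{z\le w:z_j\le t\}\ge\eta\,\mu_k(D(w)).$$
Directly from this definition,
$$q(k,y)\le w\ \text{ and }\ y\preceq w\quad\Longrightarrow\quad\mu_k(D(y)\cap D(w))\ge\eta\,\mu_k(D(y)).\tag{11}$$
Call an edge $(x,y)$ *central* if $x\ge q(k(x),y)$. By (3), a random edge is central with probability at least $1-3\eta$.

For $\theta=(k,w,i)\in\mathbb Z\times\mathbb R^3\times\{1,2,3\}$ put
$$O_\theta=\{z\le w:a(w[i,z_i])\ge\eta2^k\},\qquad B_\theta=O_\theta\cap U(q(k,w)).$$
Set $B_\theta=\emptyset$ if $\mu_k(D(w))=0$. When nonempty, $O_\theta$ is an orthant and $B_\theta$ is a box. On both, $a\ge\eta2^k$.

Let $\Lambda$ be the measure on triples $\theta$ that equals $2^{-k}d\nu(w)$ for each fixed $k$ and $i$. Define
$$r_\theta=2^{k(p'-1)}\,\frac{T1_{B_\theta}}{b},\qquad \tilde r_{k,w}=2^{k(p'-1)}\,\frac{T1_{O_{(k,w,3)}}}{b}.$$
The numerators vanish where $b=Tf$ does, since $f>0$ almost everywhere on $O_\theta$.

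**Lemma 9.** Pointwise, $r_\theta\lesssim1$, $\sum_k\tilde r_{k,w}\lesssim1$ and $\int r_\theta\,d\Lambda(\theta)\lesssim1$.

*Proof.* For $\sigma$-almost every $z$,
$$\sum_{k:\ \eta2^k\le a(z)}2^{k(p'-1)}\lesssim f(z).$$
Applying $T$ gives the first two bounds. The third follows in the same way once we show that $Z=\{w:z\in B_{(k,w,i)}\}$ has $\nu(Z)\le2^{k+2}/\eta$.

For $y,w\in Z$ we have $q(k,y)\le z\le w$. By (11) and Fubini's theorem, each $y\in Z$ satisfies
$$\eta\,\mu_k(D(y))\,\nu\{w\in Z:y\preceq w\}\le\int_{D(y)}a\,d\mu_k\le2^{k+1}\mu_k(D(y)).$$
Lemma 5 now gives the bound on $\nu(Z)$. ∎

For $x\le w$, let $\theta(x,w)=(k(x),w,i)$, where $i$ is the least index with $x\in B_{(k(x),w,i)}$, if there is one. Call $(x,y,w)$ *faithful* if $\theta=\theta(x,w)$ exists and
$$\mu_k(B_\theta\cap D(y))\ge\eta\,\mu_k(D(y)\cap D(w)),\qquad k=k(x).$$

**Lemma 10.** If $(x,y)$ is a random edge and $w$ is attached to $x$, then $(x,y,w)$ is faithful with probability at least $1-15\eta$.

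*Proof.* Apply (4) and the centrality estimate to the random edge $(x,w)$. They show that $\theta(x,w)$ exists outside an event of probability $9\eta$.

Given $(k(x),y,w)$, the law of $x$ is proportional to $a^{-1}\mu_k$ on $D(y)\cap D(w)$. It thus has density at most $2$ with respect to the normalized restriction of $\mu_k$ to that set. For each $i$ for which the required inequality fails, $x$ belongs to $B_{(k,w,i)}$ with conditional probability at most $2\eta$. Sum over the three values of $i$. ∎

We have $2^{k(p'-1)}\sigma\ge2^{1-p'}\mu_k$. Together with (11), this gives
$$(x,y)\text{ central},\ \ (x,y,w)\text{ faithful},\ \ y\preceq w\quad\Longrightarrow\quad r_{\theta(x,w)}(y)\gtrsim\rho(x,y).\tag{12}$$

### 4.3. The case $\mathbb E(\rho+\rho^*)>\tau$

By duality, assume $\mathbb E\rho>\tau/2$. With $t=\tau/4$ we have $\pi\{\rho\ge t\}\ge t$.

Take a random edge $(x,y)$, and attach $y'$ and $w$ to $x$. By Cauchy–Schwarz and comparability, the event $\{\rho(x,y)\ge t,\ y\preceq w\}$ has probability at least $t^2/2$. By Cauchy–Schwarz again, it holds for both $y$ and $y'$ with probability at least $t^4/4$.

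Choose $\eta=t^4/300$. With probability at least $t^4/8$, in addition both edges $(x,y),(x,y')$ are central and both triples $(x,y,w),(x,y',w)$ are faithful.

Given $(x,y,y')$, the law of $\theta(x,w)$ is dominated by $\Lambda$. Using (12), then (10) with $\psi=r_\theta^p$, and then Lemma 9, we get
$$1\lesssim\int\mathbb E\min(r_\theta(y),r_\theta(y'))^p\,d\Lambda\le S\int\mathbb E\,r_\theta(y)^p\,d\Lambda\lesssim S.$$

### 4.4. The case $\mathbb E(\rho+\rho^*)\le\tau$

By duality, assume $\pi\{\rho\ge\rho^*\}\ge1/2$. Choose $\eta=c_0/1200$. Let $H$ be the set of central edges $(x,y)$ with
$$P^x\{w:(x,y,w)\text{ is not faithful}\}\le300\eta.$$
By Lemma 10 and Markov's inequality, $\pi(H)\ge9/10$.

Apply Proposition 8, and use its distinguished third coordinate in the definition of $\tilde r$. Let $\Omega$ be the event that its three conclusions hold and that $(u,y,w)$ and $(u,y',w)$ are faithful. Then $\mathbb P(\Omega)\ge c_0-600\eta=c_0/2$.

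On $\Omega$, (12) gives
$$\min(r_\theta(y),r_\theta(y'))\gtrsim\rho(u,y),\qquad\theta=\theta(u,w).\tag{13}$$
Also on $\Omega$, the orthant $O_{(k(v),w,3)}$ contains $D(w[3,v_3])$, and $y,y'\preceq w[3,v_3]$. The edges $(v,y)$ and $(v,y')$ are central. So (11) and conclusion 3 of the proposition give
$$\min\big(\tilde r_{k,w}(y),\tilde r_{k,w}(y'),\rho_k(w)\big)\gtrsim\rho_k(y),\qquad k=k(v).\tag{14}$$

Put $\gamma=(p-1)/s\in(0,1]$. For $\theta=(k,w,i)$ and $\mathbf k=(k_1,\dots,k_s)\in\mathbb Z^s$, define
$$\psi_{\theta,\mathbf k}=r_\theta\prod_{j=1}^s\tilde r_{k_j,w}^{\ \gamma}\ \rho_{k_j}(w)^{1-\gamma},$$
with the convention $0^0=1$. Since $1+s\gamma=p$, the function $b^p\psi_{\theta,\mathbf k}$ is a constant multiple of a function of the form (1). So (10) applies to it.

Hölder's inequality, the identity $\sum_k\rho_k(w)=1$, and Lemma 9 give
$$\int\sum_{\mathbf k}\psi_{\theta,\mathbf k}\,d\Lambda\le\int r_\theta\Big(\sum_k\tilde r_{k,w}\Big)^{p-1}d\Lambda\lesssim1.\tag{15}$$
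For the lower bound, put $\Sigma(w)=\sum_k\min(\tilde r_{k,w}(y),\tilde r_{k,w}(y'),\rho_k(w))$. Then
$$\sum_{\mathbf k}\min(\psi_{\theta,\mathbf k}(y),\psi_{\theta,\mathbf k}(y'))\ge\min(r_\theta(y),r_\theta(y'))\,\Sigma(w)^s.$$

Let $\alpha=\mathbb P(\Omega\mid x,y,y',u,w)$. When $\alpha>0$, (13) holds. Since $k(v)$ has conditional law $(\rho_k(y))_k$, (14) gives $\Sigma(w)\gtrsim\alpha$. Given $(x,y,y')$, the law of $\theta(u,w)$ is dominated by $\rho_k(y)\,d\Lambda(k,w,i)$. Therefore
$$\int\sum_{\mathbf k}\mathbb E\min(\psi_{\theta,\mathbf k}(y),\psi_{\theta,\mathbf k}(y'))\,d\Lambda\gtrsim\mathbb E\,\alpha^s\ge(c_0/2)^s.$$
By (10) and (15), the left side is $\lesssim S$. Hence $S\gtrsim1$, and Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

Finitely supported measures can be *thickened* into weights. Spread each atom $x$ of $\sigma$ uniformly over $x+[-\varepsilon,0]^n$, and each atom $y$ of $\omega$ over $y+[0,\varepsilon]^n$. For small $\varepsilon$, the relation $x\le y$ is preserved in both directions. So $T$ and $T^*$ depend only on averages over the cubes, and their norms are unchanged. An indicator function corresponds to a function $0\le\phi\le1$ on the atoms.

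**A finite example.** Fix $L\ge1$.

- For each closed dyadic interval $I=[\alpha,\beta]\subset[0,1]$ of generation $j<4^L$, take the point $y=(\beta,-\alpha,j)$.
- For each dyadic block $J\subset\{0,\dots,4^L-1\}$ of cardinality $2^k$ with $L<k\le2L$, and each dyadic interval $I'=[\alpha',\beta']\subset[0,1]$ of generation $\max J$, take the point $x=(\beta',-\alpha',\min J)$.

Then $x\le y$ exactly when $I'\subset I$ and $j\in J$. If $n>3$, append zero coordinates.

Put $\mu(x)=|I'|$. Then
$$a(x):=\#\{y:y\ge x\}=\#J,\qquad b(y):=\mu(D(y))=L|I|.$$
Each of the $L$ values of $k$ contributes $|I|$ to $b(y)$. Define the masses
$$\sigma(x)=a(x)^{1-p'}\mu(x),\qquad\omega(y)=b(y)^{1-p}.$$
For $f=a^{p'-1}$ we have $Tf=b$ and $\|Tf\|_p^p=\sum_yb(y)=\sum_xa(x)\mu(x)=\|f\|_p^p$. Hence $N_{p,p}\ge1$.

Let $r>1$ and $t_k\in[0,1]$, and let $(\lambda_k)$ be a positive geometric progression with ratio different from $1$. Then
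$$\Big(\sum_k\lambda_kt_k\Big)^r\le C\sum_k\lambda_k^rt_k,\tag{16}$$
where $C$ depends only on $r$ and the ratio. To see this, arrange the $\lambda_k$ increasingly. The partial sums $s_k$ are $O(\lambda_k)$, so $s_k^r-s_{k-1}^r\le C\lambda_k^rt_k$.

Let $0\le\phi\le1$, and let $t_k$ be the $\mu$-average of $\phi$ over $\{x\le y:a(x)=2^k\}$. Then $T\phi(y)=b(y)L^{-1}\sum_k2^{k(1-p')}t_k$. By (16),
$$(T\phi(y))^p\omega(y)\le CL^{1-p}\sum_{x\le y}a(x)^{-p'}\phi(x)\mu(x).$$
For the adjoint, the numbers $b(y)$ with $y\ge x$ form a geometric progression, and $a(x)\ge L$. So (16) gives
$$(T^*\phi(x))^{p'}\sigma(x)\le CL^{1-p'}\mu(x)\sum_{y\ge x}b(y)^{-p}\phi(y).$$
Summing these inequalities over $y$ and $x$ respectively,
$$\int(T\phi)^pd\omega\le CL^{1-p}\int\phi\,d\sigma,\qquad\int(T^*\phi)^{p'}d\sigma\le CL^{1-p'}\int\phi\,d\omega.$$

**Gluing.** Multiply $\omega$ by $L^{\min(1,p-1)}$. Both testing constants stay bounded, while the norm tends to infinity with $L$. Thicken the $L$th example. Then move it, by a dilation and a translation that preserve masses, into $[0,1]^n+(2L,-2L,0,\dots,0)$. Points of different copies are incomparable, so the sum of these weights yields the direct sum of the operators. This pair of weights has the required properties. ∎

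## 6. Proof of Theorem 3

Testing on indicators of bounded parts of $D(z)$ gives $A_{p,q}\le N_{p,q}$. For the converse we apply the bisection argument of Christ and Kiselev [4] in one coordinate at a time.

Put $K=(1-2^{1/q-1/p})^{-1}$. We prove by induction on $j=0,\dots,n$ that
$$\iint_{x\le y}f(x)g(y)\,d\sigma(x)\,d\omega(y)\le K^jA_{p,q}\|f\|_{L^p(\sigma)}\|g\|_{L^{q'}(\omega)}$$
whenever $f,g\ge0$ are supported, for some $z$, in $\{x_i\le z_i\text{ for }i>j\}$ and $\{y_i\ge z_i\text{ for }i>j\}$ respectively. The case $j=0$ is Hölder's inequality. The case $j=n$ is the theorem.

For the inductive step, normalize both norms to $1$. The function
$$F(t)=\int_{x_j\le t}f^p\,d\sigma+\int_{y_j\le t}g^{q'}d\omega$$
is continuous and increases from $0$ to $2$. Pairs with $F(x_j)=F(y_j)$ contribute nothing. For almost every other pair $x\le y$, the values $F(x_j)$ and $F(y_j)$ lie in the left and right halves of a unique dyadic subinterval of $[0,2]$.

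There are $2^r$ such intervals of generation $r$. For each, restrict $f$ and $g$ to the sets corresponding to its left and right halves. These restrictions are separated in coordinate $j$, and their norms are at most $2^{-r/p}$ and $2^{-r/q'}$. By the induction hypothesis, the integral is at most
$$K^{j-1}A_{p,q}\sum_{r\ge0}2^{r(1-1/p-1/q')}=K^jA_{p,q}.\qquad∎$$

## 7. Proof of Theorem 4

First replace each entry $A_{lk}$ by a sum of $A_{lk}$ distinct cyclic shift matrices of a large common size. This reduces the problem to a $0$–$1$ matrix with $L\ge2$ rows and $K$ columns.

Let $\Gamma=\mathbb Z_K\times\mathbb Z_2^L$, and let $\Gamma_l$ be the subgroup on which the $l$th $\mathbb Z_2$-coordinate vanishes. In the grid $\Gamma_1\times\dots\times\Gamma_L$, put
$$X_k=\{t:t_1+\dots+t_L=(k,A_{1k},\dots,A_{Lk})\}.$$
The sum map is a homomorphism onto $\Gamma$, so the sets $X_k$ are disjoint, nonempty, and of equal size.

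A *line in direction $l$* is obtained by fixing all coordinates except $t_l$. Let $Y_l$ be the set of such lines with $\sum_{j\ne l}t_j\notin\Gamma_l$. Each line in $Y_l$ contains exactly $A_{lk}$ points of $X_k$. Each point of $X_k$ lies on exactly $A_{lk}$ lines of $Y_l$. Thus the $(l,k)$ block of the incidence matrix is a permutation matrix if $A_{lk}=1$, and is zero otherwise.

To realize this incidence relation in $\mathbb R^4$, we use digit reversal, a device familiar from orthogonal range searching [3]. (See [2] for a related threshold between dimensions three and four in extremal graph theory.) Let $\xi_1(t)$ be the rank of $t$ in lexicographic order, and $\xi_2(t)$ its rank when the coordinates are read backwards. Fixing $t_1,\dots,t_{l-1}$ specifies an interval $[\alpha_1,\beta_1]$ of values of $\xi_1$. Fixing $t_{l+1},\dots,t_L$ specifies an interval $[\alpha_2,\beta_2]$ of values of $\xi_2$. So a point $t$ lies on the corresponding line exactly when
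$$(\xi_1(t),\xi_2(t),-\xi_1(t),-\xi_2(t))\le(\beta_1,\beta_2,-\alpha_1,-\alpha_2).$$
These two families of points form $X$ and $Y$.

Give $X$ and $Y$ counting measure. Testing on functions that are constant on each $X_k$ shows $N_{p,p}\ge\|A\|_{\ell^p\to\ell^p}$. The reverse inequality follows from
$$\|Tf\|_{\ell^p(Y_l)}\le\sum_kA_{lk}\|f\|_{\ell^p(X_k)}.$$
Thickening as in §5 completes the proof. ∎
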